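\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{openquestion}[thm]{Open Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title[A Menger theorem for terminal pairs in grids]{A Menger theorem for terminal pairs in grids of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\geq 3$, and prescribe any collection of pairs of vertices in the grid $\{0,\ldots,N-1\}^d$. We prove that the largest number $\nu$ of pairs that can be joined by vertex-disjoint paths and the least number $\tau$ of vertices whose removal separates every pair satisfy
\[
\nu\leq\tau\leq C(d)\,\nu.
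\]
The argument combines a relative boxing inequality with a crossbar construction. It yields constant-factor approximation algorithms for disjoint paths and for multicut in these grids. We also show that the analogous statement for concurrent flows is false: for every $d\geq3$, the flow--cut gap of the grid with unit capacities is unbounded.
\end{abstract}
\maketitle

\section{Introduction}

For $d\geq2$, write $G_N=\{0,\ldots,N-1\}^d$. We regard $G_N$, and every other subset of $\Z^d$, as a graph in which points at distance one are adjacent. Fix a collection $\T$ of unordered pairs of distinct vertices, and call a path a \emph{$\T$-path} if its two ends form a pair in $\T$. For a finite set $U\subset\Z^d$, let $\nu(U)$ be the largest number of vertex-disjoint $\T$-paths in $U$. Let $\tau(U)$ be the least size of a \emph{multicut}, that is, a set of vertices meeting every $\T$-path in $U$. These two quantities are central in the theory of network routing, where grids have long served as a test case because of their role in circuit layout; see \cite{Chuzhoy,KT}.

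Two classical results compare packing with separation. When $\T$ consists of all pairs with one vertex in each of two disjoint sets, Menger's theorem gives $\nu=\tau$. For general $\T$, let $\nu_e$ and $\tau_e$ be the edge versions of $\nu$ and $\tau$, and let $\nu^*$ be the largest total weight of a family of $\T$-paths, with nonnegative weights, that puts load at most one on each edge. Then
\begin{equation}\label{chain}
\nu\leq\nu_e\leq\nu^*\leq\tau_e\leq 2d\,\tau,
\end{equation}
and a theorem of Garg, Vazirani, and Yannakakis \cite{GVY} states that
\begin{equation}\label{GVY}
\tau_e\lesssim \log(1+|\T|)\,\nu^*.
\end{equation}
Throughout, the constant implicit in $\lesssim$ depends only on $d$. In general graphs the logarithm in \eqref{GVY} is necessary, and $\nu^*$ can exceed $\nu_e$ by a power of the number of vertices.

We prove that in grids of dimension at least three neither loss occurs, so that all five quantities in \eqref{chain} are comparable.

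\begin{thm}\label{Menger}
Let $d\geq3$. For every $N$ and every collection of pairs $\T$,
\[
\tau(G_N)\lesssim\nu(G_N).
\]
\end{thm}

The theorem fails for $d=2$. For the pairs $\{(0,i),(N-1,N-1-i)\}$, any two $\T$-paths meet, so $\nu=1$. Routing the $i$th pair along two rows and the $i$th column uses each vertex at most three times, so $\tau\geq N/3$.

Theorem \ref{Menger} will be deduced from an estimate for arbitrary sets. Let $e(A,B)$ be the number of edges between disjoint sets $A,B\subset\Z^d$, and define the relative perimeter and the perimeter by
\[
P(A;U)=e(A\cap U,U\setminus A),\qquad P(A)=P(A;\Z^d).
\]

\begin{thm}\label{General}
Let $d\geq3$. For every finite $U\subset\Z^d$ and every $\T$,
\[
\tau(U)\lesssim\nu(U)+P(U).
\]
\end{thm}

The proofs are constructive, and they give

\begin{cor}\label{Algorithm}
Fix $d\geq3$. There is a deterministic algorithm, with running time polynomial in $N$, that finds a family $\mathcal P$ of vertex-disjoint $\T$-paths in $G_N$ and a multicut $X$ with $|X|\lesssim|\mathcal P|$. In particular, the problems of maximum vertex-disjoint paths, maximum edge-disjoint paths, minimum vertex multicut, and minimum edge multicut in $G_N$ all have constant-factor approximation algorithms.
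\end{cor}

Most earlier work on grids concerns the plane. For edge-disjoint paths in the two-dimensional grid, Kleinberg and Tardos \cite{KT} obtained a constant-factor approximation, improving logarithmic guarantees due to themselves and to Aumann and Rabani \cite{AR95}. The vertex-disjoint problem is much harder there. With $n=N^2$, Chuzhoy and Kim \cite{ChK} achieved the factor $O(n^{1/4}\log n)$, and Chuzhoy, Kim, and Nimavat \cite{CKN} ruled out $2^{\log^{1-\epsilon}n}$ unless NP has randomized quasi-polynomial algorithms. Corollary \ref{Algorithm} shows that this hardness disappears in dimension three. For multicuts, Tardos and Vazirani \cite{TV} removed the logarithm from \eqref{GVY} in graphs that exclude a fixed minor. Their result does not apply here, because every graph is a minor of a three-dimensional grid. For $d\geq 3$ we know of no earlier constant bound on either $\tau_e/\nu^*$ or $\nu^*/\nu$.

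There is a second max-flow min-cut problem, in which all demands must be served at once. A function $D\colon G_N\times G_N\to[0,\infty)$ satisfies the \emph{cut condition} if
\begin{equation}\label{cutcondition}
\sum_{x,y}D(x,y)\,|\chi_A(x)-\chi_A(y)|\leq P(A;G_N)\qquad\text{for all }A\subset G_N.
\end{equation}
A \emph{routing} of $D$ assigns nonnegative weights to paths so that the paths from $x$ to $y$ have total weight $D(x,y)$. Its \emph{congestion} is the largest load on an edge. The \emph{flow--cut gap} $\gamma_d(N)$ is the least number such that every $D$ satisfying \eqref{cutcondition} has a routing with congestion at most $\gamma_d(N)$.

Linial, London, and Rabinovich \cite{LLR} and Aumann and Rabani \cite{AR98} related such gaps to embeddings into $L^1$, and their work gives $\gamma_d(N)\lesssim\log N$. The recent proof \cite{OpenAI} of the planar embedding conjecture (see \cite{GNRS}) implies that $\gamma_2(N)$ is bounded. If one is free to choose the edge capacities, then a three-dimensional grid can imitate an expander, and the gap is unbounded for a trivial reason. With unit capacities this is not possible, and Theorem \ref{Menger} might lead one to expect a bounded gap. The opposite is true.

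\begin{thm}\label{Gap}
If $d\geq3$, then $\gamma_d(N)\to\infty$ as $N\to\infty$.
\end{thm}

Our proof uses the theorem of Cheeger and Kleiner \cite{CK} that the Heisenberg group does not embed in $L^1$. It is qualitative, which leaves

\begin{openquestion}
What is the order of growth of $\gamma_d(N)$ for fixed $d\geq3$?
\end{openquestion}

Theorem \ref{General} is proved by an induction on scales. The logarithm is avoided because the cubes passed from one stage to the next have at most half the total surface area of the cube they come from. These cubes are supplied by the next lemma. A \emph{dyadic cube} is a set $Q=2^k(a+[0,1)^d)\cap\Z^d$ with $k\geq0$ and $a\in\Z^d$. Its side is $\ell(Q)=2^k$, and $3Q$ is the concentric cube of side $3\ell(Q)$. We put $\alpha=(d-1)/d$.

\begin{lemma}\label{Boxing}
There is a constant $C_0=C_0(d)$ with the following property. Let $Y\subset U\subset\Z^d$ with $Y$ finite, and suppose that every $A\subset Y$ satisfies
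\begin{equation}\label{iso}
P(A;U)\geq\frac{1}{3d}|A|^\alpha.
\end{equation}
Then $Y$ is covered by finitely many dyadic cubes $Q_j$ such that
\[
|Q_j|\leq C_0|Y|\qquad\text{and}\qquad\sum_j\ell(Q_j)^{d-1}\leq C_0\,P(Y;U).
\]
\end{lemma}

This is a relative form of Gustin's boxing inequality \cite{Gustin}. A dyadic version of that inequality in $\R^d$, in which cubes are likewise selected by a density threshold, was proved by Spector, Stockdale, and Stolyarov \cite{SSS}. What matters in Lemma \ref{Boxing} is that the boundary of $U$ does not appear on the right. We also use the established strategy of splitting a graph along sparse cuts and then linking terminals to a crossbar; see \cite{CKS,KT}. Our splitting has bounded total cost, as does Friedrich's decomposition of planar domains into John domains \cite{Friedrich}.

Section \ref{routing} contains the routing lemma needed for Theorems \ref{Menger} and \ref{General}, and Section \ref{lamination} constructs the building block for Theorem \ref{Gap}. The results stated above are proved in Section \ref{proofs}. From now on $d\geq3$, and disjoint paths are vertex-disjoint.

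\section{A Routing Lemma}\label{routing}

In this section all intervals are intervals of integers. We use two standard inequalities. The first follows from the Loomis--Whitney inequality \cite{LW}: for finite $A$,
\begin{equation}\label{LW}
P(A)\geq2d\,|A|^\alpha.
\end{equation}
The second holds in every box $B$ with sides at most $s$:
\begin{equation}\label{Cheeger}
|A\cap B|\,|B\setminus A|\leq s|B|\,P(A;B),\quad\text{so}\quad
\min\{|A\cap B|,|B\setminus A|\}\leq2s\,P(A;B).
\end{equation}
To see this, join each ordered pair of points of $B$ by correcting the coordinates in order, and note that each edge is used at most $s|B|$ times.

Our aim is to show that if a set carries few disjoint $\T$-paths, then all of its $\T$-paths meet a subset of small volume and small relative perimeter.

\begin{lemma}\label{Routing}
For all $\Lambda,\theta>0$ there is $\epsilon=\epsilon(d,\Lambda,\theta)>0$ with the following property. Let $Q$ be a dyadic cube of side $\ell$, and let $V\subset3Q$ satisfy
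\[
P(V)\leq\Lambda\ell^{d-1},\qquad\nu(V)\leq\epsilon\ell^{d-1}.
\]
Then some set $Y\subset V$ meets every $\T$-path in $V$ and satisfies
\[
|Y|\leq\theta\ell^d,\qquad P(Y;V)\leq\theta\ell^{d-1}.
\]
\end{lemma}

We need three preparations. The first is a standard crossbar, of a kind that goes back to Kolmogorov and Barzdin \cite{KB}. It is the only step in the proof of Theorem \ref{Menger} that requires $d\geq3$.

\begin{lemma}\label{Crossbar}
Let $m\geq1$, $r=4dm$, and $S=\{(2a,r):a\in[0,m)^{d-1}\}$. Any family of disjoint pairs of points of $S$ can be joined by disjoint paths whose interior vertices lie in $[0,r)^d$.
\end{lemma}

\begin{proof}
Run a wire downward from each point of $S$. Two wires in horizontal positions $p$ and $q=p+2e_i$ can be exchanged within two layers, using a horizontal direction $j\neq i$. The first wire moves through $p,\ p+e_j,\ p+e_i+e_j,\ q+e_j$, descends one step, and moves to $q$. The second moves from $q$ to $p+e_i$, descends one step, and moves to $p$. Only horizontal positions in $\{p,q\}+\{0,1\}^{d-1}$ are used, so disjoint exchanges can be made simultaneously.

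By K\H{o}nig's edge-coloring theorem, a permutation of a finite product $A\times B$ is a composition of three permutations, which change only the first, the second, and the first coordinate, respectively. By induction, a permutation of $[0,m)^{d-1}$ is a composition of $2d-3$ permutations that each change one coordinate. Odd--even transposition sorting \cite[Section 5.3.4]{Knuth} realizes each of these in $m$ rounds of disjoint exchanges. We can therefore permute the wires arbitrarily in $2m(2d-3)<r$ layers. Bring the two wires of each pair to consecutive positions along a Hamiltonian path of $[0,m)^{d-1}$, join them through their midpoint in the next layer, and discard the unused wires.
\end{proof}

The second preparation holds in any graph.

\begin{lemma}\label{Linking}
Let $H$ be a finite graph, $S$ a set of its vertices, and $\T$ a collection of pairs. There are integers $a,b\geq0$ and a set of vertices $X$ such that
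\begin{enumerate}
\item there are $a$ disjoint pairs in $\T$ whose $2a$ vertices are joined to $S$ by $2a$ disjoint paths;
\item $H$ contains $b$ disjoint $\T$-paths;
\item $|X|\leq6a+b$, and no component of $H-X$ that meets $S$ contains a pair in $\T$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a set of vertices $A$, let $\partial A$ consist of those vertices of $A$ that lie in $S$ or have a neighbor outside $A$. Put $\beta(A)=|\partial A|$ and $A^\circ=A\setminus\partial A$. Since $(A\cap B)^\circ=A^\circ\cap B^\circ$ and $(A\cup B)^\circ\supset A^\circ\cup B^\circ$, we have
\begin{equation}\label{submodular}
\beta(A\cup B)+\beta(A\cap B)\leq\beta(A)+\beta(B).
\end{equation}
By Menger's theorem, the largest number of disjoint paths from a set $I$ to $S$ equals $\min_{A\supset I}\beta(A)$.

Choose a family of pairs as in (1) that is maximal under inclusion, and let $I$ be the set of its $2a$ vertices. By \eqref{submodular} there is a largest set $A\supset I$ with $\beta(A)=2a$. Every proper superset of $A$ has $\beta\geq2a+1$. Let $A_1,\ldots,A_n$ be the maximal supersets of $A$ with $\beta=2a+1$.

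The sets $A_i\setminus A$ are disjoint. Indeed, if $i\neq j$ and $A_i\cap A_j\neq A$, then \eqref{submodular} gives $\beta(A_i\cup A_j)\leq2a+1$, contrary to maximality. Moreover, each pair in $\T$ that lies in $H-A$ lies in some $A_i$. For such a pair cannot be added to our family, so it is contained in a set $B\supset I$ with $\beta(B)\leq2a+1$. Since $\beta(A\cap B)\geq 2a$, it follows that $\beta(A\cup B)\leq2a+1$.

Put $k_i=|\partial A\setminus\partial A_i|$, so that $|\partial A_i\setminus\partial A|=k_i+1$. A vertex of $\partial A\setminus\partial A_i$ is not in $S$, so it has a neighbor outside $A$, and all such neighbors lie in $A_i\setminus A$. Hence $\sum_ik_i\leq2a$.

Call $i$ \emph{active} if some $\T$-path in $H-A$ has both ends in $A_i$. If $k_i=0$, this path stays in $A_i\setminus A$, because leaving $A_i$ and returning would require two vertices of $\partial A_i\setminus\partial A$. Thus (2) holds when $b$ is the number of active indices with $k_i=0$. Let $X$ be the union of $\partial A$ and the sets $\partial A_i$ with $i$ active. Then
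\[
|X|\leq2a+2\sum_ik_i+b\leq6a+b.
\]
A component of $H-X$ that meets $S$ is disjoint from $A$ and from every active $A_i$. If it contained a pair in $\T$, that pair would lie in some $A_i$, and $i$ would be active. This contradiction proves (3).
\end{proof}

The third preparation combines the first two in a cube that may have a few holes. Put $c_1=1/(200d)$ and $C_1=(4d)^d$.

\begin{lemma}\label{OneCube}
Let $m\geq1$, let $K\subset\Z^d$ be a cube of side $s\geq8dm$, and let $V\subset\Z^d$ be a finite set with
\[
|V\cap K|\geq|K|/2,\qquad\nu(V)+P(V;K)\leq c_1m^{d-1}.
\]
Then there are a set $Z\subset V$ with $|Z|\leq C_1m^{d-1}$ and a union $W$ of components of $V\setminus Z$ such that $W$ contains no $\T$-path and $|W\cap K|\geq|K|/4$.
\end{lemma}

\begin{proof}
We may assume $K=[0,s)^d$. Take $r$ and $S$ from Lemma \ref{Crossbar} and put $R=[0,r)^d$. Apply Lemma \ref{Linking} to the graph $H=V\setminus R$ and the set $S\cap V$. Lemma \ref{Crossbar} completes the $2a$ paths to $a$ disjoint $\T$-paths in $V\cup R$. Each of these that is not contained in $V$ uses an edge counted by $P(V;K)$. Therefore $a\leq\nu(V)+P(V;K)$ and $b\leq\nu(V)$, which gives
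\[
|X|\leq7c_1m^{d-1}.
\]
Let $W$ be the union of the components of $H-X$ that meet $S$. Let $Z$ consist of $X$ and the vertices of $V\cap R$ with a neighbor outside $R$. Then $|Z|\leq|X|+2dr^{d-1}\leq C_1m^{d-1}$, and $W$ is a union of components of $V\setminus Z$ that contains no $\T$-path.

It remains to bound the volume of $W$. The box $B=[0,s)^{d-1}\times[r,s)$ misses $R$, so
\[
P(W;B)\leq P(V;K)+2d|X|\leq15dc_1m^{d-1}.
\]
Consider the $m^{d-1}$ vertical columns of $B$ that start at points of $S$. Each has at least $s/2$ vertices. By \eqref{Cheeger} we have $|K\setminus V|\leq2sP(V;K)$, so at most $4P(V;K)$ of these columns miss $V$. At most $P(V;K)$ meet both $V$ and its complement, and at most $|X|$ meet $X$. The others lie in $W$, and there are at least $(1-12c_1)m^{d-1}$ of them. Hence
\[
|W\cap B|\geq sm^{d-1}/4>2sP(W;B).
\]
By \eqref{Cheeger}, this forces $|W\cap B|\geq|B|/2\geq|K|/4$.
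\end{proof}

\begin{proof}[Proof of Lemma \ref{Routing}]
We first record how density passes from a dyadic cube $K$ to its parent $K'$. If $|A\cap K|\geq|K|/4$ and $P(A;K')\leq2^{-d-4}\ell(K')^{d-1}$, then the minimum in \eqref{Cheeger}, applied in $K'$, is less than $|A\cap K'|$. Therefore
\begin{equation}\label{parent}
|K'\setminus A|\leq2\ell(K')P(A;K')\leq|K'|/2.
\end{equation}

Fix a power of two $M\geq8d$ with $2dC_1M^{1-d}\leq2^{-d-5}$, and put
\[
c_2=\min\{2^{-d-5},\,c_1M^{1-d}/2\}.
\]
Let $\eta'<\eta$ be negative powers of two, to be chosen in terms of $d,\Lambda,\theta$. Set
\[
L=\eta\ell,\qquad s=\eta'\ell,\qquad\epsilon=c_2(\eta')^{d-1}.
\]
Then $\nu(V)\leq c_2s^{d-1}$. If $s<M$, this implies $\nu(V)=0$, and we take $Y=\emptyset$. Otherwise $m=s/M$ is a positive integer.

Call a dyadic cube $K\subset3Q$ of side at most $L$ \emph{bad} if $P(V;K)>c_2\ell(K)^{d-1}$. The maximal bad cubes are disjoint, so their union has at most $LP(V)/c_2$ vertices. Let $\mathcal R$ be the family of dyadic cubes of side $L$ that contain a vertex of $V$ lying in no bad cube. It has at most $(3/\eta)^d$ members.

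Fix $R\in\mathcal R$ and such a vertex $x$, and consider the dyadic cubes $K'$ with $x\in K'\subset R$. Starting from $\{x\}$ and iterating \eqref{parent}, we see that $V$ fills at least half of each of them. The one of side $s$, which we call $K$, satisfies
\[
\nu(V)+P(V;K)\leq2c_2s^{d-1}\leq c_1m^{d-1}.
\]
Lemma \ref{OneCube} provides sets $Z_R$ and $W_R$, and $2d|Z_R|\leq2^{-d-5}s^{d-1}$ by the choice of $M$. For dyadic $K'$ with $K\subset K'\subset R$ we obtain
\[
P(W_R;K')\leq P(V;K')+2d|Z_R|\leq2^{-d-4}\ell(K')^{d-1}.
\]
Iterating \eqref{parent} again, now from $K$ up to $R$, gives
\[
|R\setminus W_R|\leq2L\bigl(P(V;R)+s^{d-1}\bigr).
\]

Put $Z=\bigcup_RZ_R$ and $Y=Z\cup(V\setminus\bigcup_RW_R)$. A path in $V\setminus Y$ starts in some $W_R$ and avoids $Z_R$. It therefore stays in $W_R$ and is not a $\T$-path. For the same reason, every edge from $V\setminus Y$ to $Y$ ends in $Z$. Consequently
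\begin{align*}
P(Y;V)&\leq2d|Z|\leq(3/\eta)^d(\eta')^{d-1}\ell^{d-1},\\
|Y|&\leq(c_2^{-1}+2)\eta\Lambda\ell^d+3(3/\eta)^d(\eta')^{d-1}\ell^d.
\end{align*}
The required bounds follow on choosing first $\eta$ and then $\eta'$ small enough.
\end{proof}

\section{A Lamination Lemma}\label{lamination}

In this section we work in $\R^d=\R^{d-1}\times\R$, with coordinates $(x',z)$, and put $\Omega=(0,1)^{d-1}$. We shall split a flat interface into thin layers that reproduce a graph with a large flow--cut gap. If the layers have slopes of order $t$, the area increases only by $O(t^2)$, while the chambers between the layers have thickness of order $t$. Demands of size $t^{3/2}$ are then large compared with the added area and small compared with the capacity of the chambers.

A \emph{stack} is a sequence $\mathcal S_0,\ldots,\mathcal S_T$ of finite tilings of $\Omega$ by open convex polytopes, with $\mathcal S_0=\mathcal S_T=\{\Omega\}$. Its graph $\Gamma$ has the vertices $(j,\Pi)$ with $\Pi\in\mathcal S_j$. An edge of length $1/T$ joins $(j-1,\Pi)$ to $(j,\Pi')$ whenever $\Pi\cap\Pi'\neq\emptyset$. In the path metric $\rho_\Gamma$, the bottom vertex $v_-$ and the top vertex $v_+$ are at distance one.

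\begin{lemma}\label{Stack}
For every $g>0$ there are a stack, weights $c_e\geq0$ on the edges of its graph, and weights $D_0(v,w)\geq0$ on pairs of vertices such that
\[
\frac1T\sum_ec_e=1,\qquad\sum_{v,w}D_0(v,w)\rho_\Gamma(v,w)\geq g,
\]
and, for every real function $f$ on the vertices,
\begin{equation}\label{graphineq}
\sum_{v,w}D_0(v,w)|f(v)-f(w)|\leq\sum_{e=\{v,w\}}c_e|f(v)-f(w)|.
\end{equation}
\end{lemma}

\begin{proof}
The least distortion of an embedding of $\Gamma$ into $L^1$ is the value of a linear program: find a nonnegative combination of cut metrics that dominates $\rho_\Gamma$ and minimizes the largest stretch of an edge. The dual program maximizes $\sum D_0\rho_\Gamma$ subject to $\sum_ec_e=T$ and to \eqref{graphineq} for characteristic functions; compare \cite{LLR,GNRS}. Integration over level sets extends \eqref{graphineq} to all $f$. It is therefore enough to find stacks whose graphs have arbitrarily large distortion.

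The integer Heisenberg group has a Cayley graph on $\Z^3$ in which $(j,p,q)$ is joined to
\[
(j+1,p,q),\qquad(j,p+1,q+j),\qquad(j,p,q+1).
\]
By \cite{CK}, the finite subsets of this graph do not embed into $L^1$ with uniformly bounded distortion. Let $o_j=0$ for even $j$ and $o_j=1/2$ for odd $j$, and define
\[
\Pi(j,p,q)=\{(p+a,\;q+ja+b):o_j<a<o_j+1,\ 0<b<1\}.
\]
For each $j$, these parallelograms form the tiling of the $(\xi_1,\xi_2)$-plane cut out by the lines $\xi_1\in o_j+\Z$ and $\xi_2-j\xi_1\in\Z$. Let $\Gamma_\infty$ be the graph on $\Z^3$ that joins intersecting tiles of consecutive levels.

If $\Pi(j,p,q)$ meets $\Pi(j+1,p',q')$, then $|p'-p|\leq1$ and $|q'-q-j(p'-p)|\leq2$, so the Cayley distance between the two vertices is at most $4$. Conversely, $\Pi(j,p,q)$ meets $\Pi(j+1,p,q)$: take $a=3/4$ in both, with $b=7/8$ and $b=1/8$, respectively. The other two kinds of Cayley edges join tiles with a common side. Consecutive tilings have no line in common, so some tile of the next level meets both of these. Thus $\Gamma_\infty$ is bi-Lipschitz equivalent to the Cayley graph.

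Choose a finite subset $F$ of $\Gamma_\infty$ with distortion greater than $g$, and a shortest path between each two of its points. Take a square containing all tiles on these paths, and an interval of levels extending more than $\operatorname{diam}F$ beyond those of $F$ in both directions. Intersect the tilings at these levels with the square, and add a trivial tiling at each end. This does not change the number of edges in a shortest path between points of $F$. Rescaling the square and multiplying by $(0,1)^{d-3}$ gives the stack.
\end{proof}

Let $u$ map an open box $\mathcal B\subset\R^d$ to a finite metric space with metric $\rho$. We call $u$ \emph{polyhedral} if finitely many hyperplanes divide $\mathcal B$ into cells on which $u$ is constant. Its jump set $J_u$ is the union of the closed $(d-1)$-dimensional faces across which the value changes, and we take $u$ to be locally constant off $J_u$. With $u^\pm$ denoting the values on the two sides, put
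\[
\sigma=\rho(u^+,u^-)\,\mathcal H^{d-1}|_{J_u},
\]
and write $\|\sigma\|$ for the total mass of $\sigma$.

\begin{defin}
A \emph{configuration} in $\mathcal B$ is a triple $(u,\mu,\lambda)$ such that
\begin{enumerate}
\item $u$ is polyhedral;
\item $\mu$ is a finite, nonnegative, absolutely continuous measure on $\mathcal B\times\mathcal B$, supported in $K\times K$ for a compact set $K\subset\mathcal B\setminus J_u$;
\item $\lambda\colon\mathcal B\to[0,2]$ is a Borel function with compact support, constant in a neighborhood of $\sigma$-almost every point;
\item every smooth real function $F$ satisfies
\begin{equation}\label{load}
\iint|F(x)-F(y)|\,d\mu(x,y)\leq\int\lambda|\nabla F|\,dx.
\end{equation}
\end{enumerate}
Its \emph{energy} is $E=\iint\rho(u(x),u(y))\,d\mu(x,y)$.
\end{defin}

\begin{lemma}\label{Lamination}
For every $g>0$ there are $\kappa\in(0,1)$ and a configuration $(u_*,\mu_*,\lambda_*)$ in $\Omega\times(-1,1)$, with values in the graph of a stack, such that $u_*$ has boundary trace $v_\pm$ where $\pm z>0$, and
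\[
\lambda_*\leq1,\qquad1\leq\|\sigma_*\|\leq1+\kappa,\qquad\int\lambda_*\,d\sigma_*\leq2\kappa,\qquad E_*\geq g\kappa.
\]
\end{lemma}

\begin{proof}
Take the stack and weights of Lemma \ref{Stack}. For $1\leq j<T$, let $h_j(x')$ be the distance from $x'$ to the complement of the union of the open tiles in $\mathcal S_j$. This function is $1$-Lipschitz, piecewise affine, and positive exactly on the tiles. Put $\phi_j=\sum_{1\leq i<j}h_i$ for $1\leq j\leq T$, and $\phi_0=-\infty$, $\phi_{T+1}=+\infty$. To the vertex $v=(j,\Pi)$ we assign the connected open chamber
\[
O_v=\{(x',z):x'\in\Pi,\ \phi_j(x')<z<\phi_{j+1}(x')\},
\]
and we set $u_0=v$ on $O_v$. The chambers cover $\Omega\times\R$ except for the graphs of $\phi_1,\ldots,\phi_T$, and these functions vanish on $\partial\Omega$. If an edge $e$ joins $(j-1,\Pi)$ to $(j,\Pi')$, then the graph of $\phi_j$ over $\Pi\cap\Pi'$ is the interface between the two chambers. Up to a set of dimension $d-2$, there are no other interfaces.

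For each such $e$, choose a closed $(d-1)$-dimensional cube $\Delta_e\subset\Pi\cap\Pi'$. For small $\eta>0$, the cylinders
\[
Z_e=\{(x',z):x'\in\Delta_e,\ |z-\phi_j(x')|\leq2\eta\}
\]
are disjoint, and each meets the jump set only in its own interface. The two \emph{ends} of $Z_e$, on which $\eta\leq\pm(z-\phi_j)\leq2\eta$, are compact subsets of the two chambers. They are vertical translates of each other, so the means of a smooth function $F$ over them differ by at most $|\Delta_e|^{-1}\int_{Z_e}|\partial_zF|$.

Choose a smooth connected domain $B_v$, compactly contained in $O_v$, that contains all the ends lying in $O_v$. Let $m_v$ be normalized Lebesgue measure on $B_v$, and put
\[
B=\bigcup_vB_v,\qquad\mu_0=\sum_{v,w}D_0(v,w)\,m_v\otimes m_w.
\]
Let $f(v)=\int F\,dm_v$. The Poincar\'e inequality in $B_v$ bounds $\int|F-f(v)|\,dm_v$, and the difference between $f(v)$ and the mean of $F$ over any end in $B_v$, by a multiple of $\int_{B_v}|\nabla F|$. Hence \eqref{graphineq} implies
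\begin{equation}\label{model}
\iint|F(x)-F(y)|\,d\mu_0\leq\sum_e\frac{c_e}{|\Delta_e|}\int_{Z_e}|\partial_zF|+C_*\int_B|\nabla F|,
\end{equation}
where $C_*$ depends on the construction but not on $F$.

For $0<t<1$, let $\Psi(x',z)=(x',tz)$ and $\kappa=t^{3/2}$, and define
\[
u_*=u_0\circ\Psi^{-1},\qquad\mu_*=\kappa\,(\Psi\times\Psi)_\#\mu_0,\qquad
\lambda_*=\kappa\sum_e\frac{c_e}{|\Delta_e|}\chi_{\Psi(Z_e)}+\frac{C_*\kappa}{t}\chi_{\Psi(B)}.
\]
Applying \eqref{model} to $F\circ\Psi$ gives \eqref{load}. When $t$ is small, the compressed interfaces, cylinders, and domains lie in $\{|z|<1/2\}$, and $\lambda_*\leq1$. The measure $\sigma_*$ is $1/T$ times surface measure on the $T$ graphs $z=t\phi_j(x')$. Their area elements lie between $1$ and $1+T^2t^2$, which is at most $1+\kappa$ for small $t$. This gives the bounds on $\|\sigma_*\|$. The closure of $\Psi(B)$ misses the graphs, so
\[
\int\lambda_*\,d\sigma_*\leq\kappa(1+\kappa)\frac1T\sum_ec_e\leq2\kappa.
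\]
The function $\lambda_*$ is constant near every point of the graphs that does not lie over the boundary of some $\Delta_e$. Finally, $E_*=\kappa\sum D_0\rho_\Gamma\geq g\kappa$.
\end{proof}

\section{Proofs of the Main Results}\label{proofs}

We start with two observations. First, for finite sets $A\subset Y\subset U$, where $U$ itself may be infinite,
\begin{equation}\label{split}
P(A;U)+P(Y\setminus A;U)=P(Y;U)+2e(A,Y\setminus A).
\end{equation}
Second, let $Q$ be a dyadic cube of side $\ell$, and let $Q^t$ be the set of vertices within $\ell^\infty$-distance $t$ of $Q$. The shells $Q^{t+1}\setminus Q^t$, $0\leq t<\ell$, are disjoint subsets of $3Q$, and a vertex outside $Q^t$ has at most one neighbor in $Q^t$. For every set $Y$ there is thus an integer $0\leq t<\ell$ with
\begin{equation}\label{shell}
e(Y\cap Q^t,Y\setminus Q^t)\leq|Y\cap3Q|/\ell.
\end{equation}

\begin{proof}[Proof of Lemma \ref{Boxing}]
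Since $\alpha<1$, we can fix $\delta\in(0,1)$ with $\delta^\alpha/(3d)-2\cdot6^d\delta\geq\delta$. We prove the lemma with $C_0=3^d/\delta$ by induction on $|Y|$.

If $Y\neq\emptyset$, choose a dyadic cube $Q$ of largest side $\ell$ such that $|Y\cap Q|\geq\delta\ell^d$. By considering parents, we see that each dyadic cube of side $\ell$ contains fewer than $2^d\delta\ell^d$ points of $Y$. Hence $|Y\cap3Q|\leq6^d\delta\ell^d$. Take $t$ as in \eqref{shell} and put $A=Y\cap Q^t$. By \eqref{iso} and \eqref{split},
\[
P(Y\setminus A;U)\leq P(Y;U)-\frac{\delta^\alpha}{3d}\ell^{d-1}+2\cdot6^d\delta\ell^{d-1}\leq P(Y;U)-\delta\ell^{d-1}.
\]
The set $A$ is covered by $3^d$ dyadic cubes of side $\ell$, and $\ell^d\leq|Y|/\delta$. Adding these cubes to the cover of $Y\setminus A$ given by the inductive hypothesis proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{General}]
Set $\Lambda=(4d+1)3^{d-1}+1$ and $\theta=1/(4C_0)$, and take $\epsilon$ from Lemma \ref{Routing}. Define
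\[
\Phi(U)=P(U)-|U|^\alpha,
\]
so that $P(U)/2\leq\Phi(U)\leq P(U)$ by \eqref{LW}. We show by induction on $|U|$ that
\begin{equation}\label{induction}
\tau(U)\leq C'\Phi(U)+C''\nu(U),
\end{equation}
where $C'\geq1$ is large in terms of $d$, and $C''$ is large in terms of $d$ and $C'$. The empty set presents no difficulty.

\smallskip
\noindent\emph{Step 1: sparse cuts.}
Suppose that some $A\subset U$ with $|A|\leq|U|/2$ violates \eqref{iso}, and write $b=P(A;U)$. By concavity, $|U|^\alpha\leq|U\setminus A|^\alpha+\alpha|A|^\alpha$. Together with \eqref{split} in $\Z^d$, this gives
\[
\Phi(A)+\Phi(U\setminus A)\leq\Phi(U)+2b-|A|^\alpha/d\leq\Phi(U)-b.
\]
We also have
\[
\tau(U)\leq\tau(A)+\tau(U\setminus A)+b,\qquad\nu(A)+\nu(U\setminus A)\leq\nu(U).
\]
Thus \eqref{induction} follows from the inductive hypothesis. We may assume from now on that \eqref{iso} holds for all $A\subset U$ with $|A|\leq|U|/2$.

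\smallskip
\noindent\emph{Step 2: light cubes.}
Call a dyadic cube $Q$ \emph{small} if $|3Q|\leq|U|/2$, and \emph{light} if
\[
P(U\cap3Q)\leq\Lambda\ell(Q)^{d-1}\qquad\text{and}\qquad\nu(U\cap3Q)\leq\epsilon\ell(Q)^{d-1}.
\]
Say that a set of vertices \emph{blocks} a cube if it meets every $\T$-path in $U$ that meets the cube. We claim that if $Q$ is small and all its dyadic subcubes, including $Q$, are light, then $Q$ is blocked by at most $4d\,\ell(Q)^{d-1}$ vertices.

We use induction on $\ell=\ell(Q)$. A single vertex always blocks itself, so let $\ell>1$. Apply Lemma \ref{Routing} to $V=U\cap3Q$ to obtain $Y$, and put $Y'=Y\cap Q^t$ with $t$ as in \eqref{shell}. All neighbors of $Y'$ lie in $3Q$, so
\[
P(Y';U)\leq P(Y;V)+|Y|/\ell\leq2\theta\ell^{d-1}.
\]
Since $Q$ is small, $|Y'|\leq|U|/2$, and Lemma \ref{Boxing} applies to $Y'$. It gives a cover by dyadic cubes $Q_j$ with
\[
\sum_j\ell(Q_j)^{d-1}\leq\tfrac12\ell^{d-1}.
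\]
Keep only those $Q_j$ that meet $Q$. They are proper dyadic subcubes of $Q$, and every $\T$-path in $U\cap Q$ meets one of them. By induction they can all be blocked with at most $2d\ell^{d-1}$ vertices in total. Adding the at most $2d\ell^{d-1}$ vertices of $Q$ that have a neighbor outside $Q$, we block $Q$. This proves the claim.

\smallskip
\noindent\emph{Step 3: some small cube is not light.}
Choose such a cube $Q$ of least side $\ell$, and put $V=U\cap3Q$, which is nonempty. If $\ell>1$, Step 2 applies to the $6^d$ dyadic cubes of side $\ell/2$ that make up $3Q$. If $\ell=1$, then $3Q$ is blocked by its own $3^d$ vertices. In either case, with $C_2=4d\cdot6^d$,
\[
\tau(U)\leq\tau(U\setminus V)+C_2\ell^{d-1}.
\]
Since $e(V,U\setminus V)\leq2d(3\ell)^{d-1}$ and $|U|^\alpha-|U\setminus V|^\alpha\leq|V|^\alpha\leq(3\ell)^{d-1}$, identity \eqref{split} yields
\[
\Phi(U\setminus V)\leq\Phi(U)-P(V)+(\Lambda-1)\ell^{d-1}.
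\]
Also $\nu(U\setminus V)\leq\nu(U)-\nu(V)$. If $C'\geq C_2$, the inductive hypothesis now gives
\[
\tau(U)\leq C'\Phi(U)+C''\nu(U)+\bigl[C'\Lambda\ell^{d-1}-C'P(V)-C''\nu(V)\bigr].
\]
As $Q$ is not light, the bracket is negative provided $C''\geq C'\Lambda/\epsilon$.

\smallskip
\noindent\emph{Step 4: every small cube is light.}
By \eqref{LW}, Lemma \ref{Boxing} applies to $U$ as a subset of $\Z^d$. It covers $U$ by dyadic cubes of volume at most $C_0|U|$. After a number of dyadic subdivisions bounded in terms of $d$, we obtain a cover by cubes $Q_j$, each small or a single vertex, with $\sum_j\ell(Q_j)^{d-1}\lesssim P(U)$. Blocking them by Step 2 gives $\tau(U)\lesssim P(U)\leq2\Phi(U)$. The constant here does not depend on $C'$ or $C''$, so \eqref{induction} holds once $C'$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Menger}]
We may assume that $\nu=\nu(G_N)\geq1$. Let $m$ be the least positive integer with $c_1m^{d-1}\geq\nu$, so that $m^{d-1}\lesssim\nu$. If $8dm>N$, then $P(G_N)\lesssim\nu$, and Theorem \ref{General} gives the result.

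Otherwise apply Lemma \ref{OneCube} with $V=K=G_N$, and put
\[
U=G_N\setminus W,\qquad p=P(W;G_N)\leq2d|Z|\lesssim\nu.
\]
Since $|W|\geq N^d/4$, the first inequality in \eqref{Cheeger} gives $|U|\leq4Np$. An axis-parallel line of $G_N$ that meets $U$ either lies in $U$ or contains an edge counted by $p$. There are therefore at most $(4d+1)p$ such lines, and
\[
P(U)\leq p+2(4d+1)p\lesssim\nu.
\]
Every $\T$-path in $G_N$ that avoids $Z$ lies in $U$. By Theorem \ref{General}, $\tau(G_N)\leq|Z|+\tau(U)\lesssim\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Algorithm}]
The objects in Lemma \ref{Linking} are found by maximum flow computations. The pairs are chosen greedily. The set $A$ is the largest minimizer of $\beta$ among supersets of $I$, and each $A_i$ is the largest minimizer among supersets of $A\cup\{v\}$ for some vertex $v$.

The proof of Lemma \ref{OneCube} uses the bound on $\nu(V)$ only for the two families of disjoint paths that it constructs. Hence, when $P(V)\leq\Lambda\ell^{d-1}$, the proof of Lemma \ref{Routing} returns in polynomial time either the set $Y$ or more than $\epsilon\ell^{d-1}$ disjoint $\T$-paths in $V$. In the case $s<M$ this only requires a search for one $\T$-path. Similarly, the proof of Lemma \ref{Boxing} returns either the cover or a subset of $Y$ that violates \eqref{iso}.

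Given $U$, go through the small dyadic cubes $Q$ with $3Q\cap U\neq\emptyset$ in order of increasing side. For each, attempt to build the blocking set of Step 2 from those already stored. If an attempt produces a set violating \eqref{iso}, stop and recurse as in Step 1. If it finds that $P(V)>\Lambda\ell^{d-1}$, or produces more than $\epsilon\ell^{d-1}$ paths, stop, keep any paths found, and recurse as in Step 3. The blocking sets needed there have already been built. If every attempt succeeds, finish as in Step 4. Recursive calls are made on disjoint proper subsets, so there are at most $2|U|$ of them. The output is a family $\mathcal P$ of disjoint $\T$-paths in $U$ and a multicut of size at most $C'\Phi(U)+C''|\mathcal P|$.

For $G_N$, we may assume that a $\T$-path exists. Run the construction of Lemma \ref{OneCube} with $V=K=G_N$ for $m=1,2,\ldots$, stopping when $8dm>N$ or when both families found have at most $c_1m^{d-1}$ paths. The preceding run, or a single path if $m=1$, supplies a family $\mathcal P'$ with $m^{d-1}\lesssim|\mathcal P'|$. Continuing as in the proof of Theorem \ref{Menger}, we obtain a family $\mathcal P$ and a multicut $X$ with $|X|\lesssim|\mathcal P'|+|\mathcal P|$. We return $X$ and the larger family. The approximation guarantees follow from \eqref{chain} and $\nu\leq\tau$, with the edges incident to $X$ serving as the edge multicut.
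\end{proof}

The last proof repeatedly replaces pieces of an interface by copies of the configuration in Lemma \ref{Lamination}. Recursive replacement of edges by graphs was used for flow--cut lower bounds by Lee and Raghavendra \cite{LR}. Here the replacement has to be carried out inside Euclidean space.

\begin{proof}[Proof of Theorem \ref{Gap}]
Fix $g>0$, and take $\kappa$ and $(u_*,\mu_*,\lambda_*)$ from Lemma \ref{Lamination}. We first construct a configuration in $(0,1)^d$ with
\begin{equation}\label{goal}
\|\sigma\|\leq2,\qquad E\geq g/6.
\end{equation}
Start with $\mu=0$, $\lambda=0$, and $u$ the characteristic function of a concentric cube of surface area one.

Suppose that the current configuration has $\|\sigma\|\geq1$ and $\int\lambda\,d\sigma<1/2$. The points of $J_u$ near which $J_u$ is a hyperplane and $\lambda$ is a constant not exceeding one form a relatively open set of $\sigma$-measure greater than $1/2$. This set contains finitely many disjoint closed $(d-1)$-dimensional cubes of total $\sigma$-measure greater than $1/2$. Subdividing them finely and shrinking the pieces, we obtain cubes $\Delta$ of total $\sigma$-measure exactly $1/2$ with the following property. If $\mathcal B_\Delta$ is the image of $\overline\Omega\times[-1,1]$ under a similarity taking $\overline\Omega\times\{0\}$ to $\Delta$, then the boxes $\mathcal B_\Delta$ are disjoint, lie in $(0,1)^d$, and miss the compact set $K$ of the configuration. Moreover, near each box $\lambda$ is a constant not exceeding one, and $u$ takes a single value on each side of the hyperplane of $\Delta$.

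Fix $\Delta$, let $r$ be its side, and let $p_-,p_+$ be these two values. Glue a new copy of $(\Gamma,\rho(p_-,p_+)\rho_\Gamma)$ to the target space by identifying $v_\pm$ with $p_\pm$. The identified subsets are isometric, so distances within each of the two spaces are unchanged. In $\mathcal B_\Delta$, replace $u$ by the transported copy of $u_*$. Add to $\lambda$ the transported copy of $\lambda_*$, and add to $\mu$ the push-forward of $r^{d-1}\mu_*$.

This scaling preserves \eqref{load}, we still have $\lambda\leq2$, and no jump is created on $\partial\mathcal B_\Delta$. The result is again a configuration. If $a=\rho(p_-,p_+)r^{d-1}$ is the old $\sigma$-measure of $\Delta$, then by Lemma \ref{Lamination}:
\begin{itemize}
\item $\|\sigma\|$ increases by an amount between $0$ and $\kappa a$;
\item $\int\lambda\,d\sigma$ increases by at most $\kappa a+2\kappa a$;
\item $E$ increases by at least $g\kappa a$.
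\end{itemize}
One \emph{round} consists of making this replacement for all the cubes $\Delta$, whose masses $a$ sum to $1/2$. After $n$ rounds we have $\int\lambda\,d\sigma\leq3n\kappa/2$, so another round is possible while $n<1/(3\kappa)$. After $n=\lceil1/(3\kappa)\rceil$ rounds, $\|\sigma\|\leq1+n\kappa/2\leq2$ and $E\geq ng\kappa/2\geq g/6$. This is \eqref{goal}.

We now pass to the grid. For $x\in G_N$, put $q_x=(x+[0,1)^d)/N$, and define
\[
D(x,y)=\tfrac12N^{d-1}\mu(q_x\times q_y).
\]
Given $A\subset G_N$, the set $\bigcup_{x\in A}q_x$ has perimeter $N^{1-d}P(A;G_N)$ in $(0,1)^d$. Apply \eqref{load} to mollifications of its characteristic function. Since $\mu$ is absolutely continuous and $\lambda\leq2$ has compact support, the limit is the cut condition \eqref{cutcondition}.

For $\xi\in(0,1)^d$, put $u_\xi(x)=u((x+\xi)/N)$. When $N$ is large, $u$ is constant on every $q_x$ that meets $K$. Then, for every $\xi$,
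\[
\sum_{x,y}D(x,y)\rho(u_\xi(x),u_\xi(y))=\tfrac12N^{d-1}E\geq\frac{g}{12}N^{d-1}.
\]
On the other hand, summing jumps along lines parallel to the coordinate vector $e_i$ gives $\int\rho(u(y),u(y+e_i/N))\,dy\leq\|\sigma\|/N$, where the integral is over those $y$ for which both points lie in $(0,1)^d$. Averaging over $\xi$, we find one for which
\[
\sum_{\{x,y\}\text{ an edge}}\rho(u_\xi(x),u_\xi(y))\leq dN^{d-1}\|\sigma\|\leq2dN^{d-1}.
\]
By the triangle inequality along paths, the first of these sums is at most the second multiplied by the congestion of any routing of $D$. Hence $\gamma_d(N)\geq g/(24d)$ for all large $N$. Since $g$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
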